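\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\porb}{\pi_1^{\rm orb}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}

\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

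\keywords{Fundamental groups, log Calabi--Yau pairs, Heisenberg groups, Jordan property}
\subjclass[2020]{Primary 14E30, 14F35; Secondary 14E07, 14J32}

\begin{document}

\title[Fundamental groups of log Calabi--Yau pairs]{Fundamental groups of log Calabi--Yau pairs up to bounded index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the orbifold fundamental groups of log canonical Calabi--Yau pairs up to an index depending only on the dimension. In dimension $n$, such a group has a normal subgroup of index at most $k(n)$ of the form $\pi_1(P)/R$, where $P$ is an $n$-dimensional principal torus bundle over an abelian variety and $R$ is a subgroup of the fundamental group of the torus. All these groups occur. In particular, nilpotency of length two is reached in bounded index. This extends a theorem of Gachet, Liu and Moraga from surfaces to all dimensions. We also give the corresponding classifications for klt Calabi--Yau pairs, for dlt Fano pairs and for log canonical Fano pairs. The last one disproves a conjecture of the same authors.
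\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Non-negative curvature tends to make fundamental groups small. Fano manifolds are simply connected, and projective manifolds with numerically trivial canonical class have virtually abelian fundamental groups. These facts have counterparts for klt pairs. The orbifold fundamental group of a klt Fano pair is finite by Braun \cite{Bra21}. That of a klt Calabi--Yau pair is virtually abelian by work of Fu, Guo, Song and Wang \cite{FGSW} and of Braun and Figueroa \cite{BF}.

Log canonical (lc) singularities allow larger groups. The complement of the zero section in a line bundle of degree $k$ on an elliptic curve is log Calabi--Yau, and its fundamental group is the Heisenberg group $H_k$; see \cite{CDY,GLM}. Gachet, Liu and Moraga showed that nothing worse happens for surfaces. By \cite[Theorem A]{GLM}, the orbifold fundamental group of an lc Calabi--Yau surface pair has a normal subgroup of index at most $7200$ which is either abelian of rank at most $4$ or a quotient of some $H_k$.

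In higher dimension, Fu and Song \cite{FS} proved that $\porb(X,\Delta)$ is virtually nilpotent when $(X,\Delta)$ is lc and $-(K_X+\Delta)$ is nef, with no bound on the index or the rank. For open varieties which are special in the sense of Campana, virtual nilpotency of length two was obtained for linear quotients by Cao, Deng, Hacon and P\u{a}un \cite{CDHP}, and for the fundamental group itself by Jiang and Li \cite{JL}. To our knowledge, these works do not bound the index in terms of the dimension.

\subsection{Main results}
We determine which groups occur in each dimension, up to bounded index. They are the following generalizations of $H_k$.

\begin{definition}
Let $P$ be an algebraic principal $(\cc^*)^r$-bundle over an abelian variety of dimension $q$. There is a central extension
\[
1\to \zz^r\to \pi_1(P)\to \zz^{2q}\to 1.
\]
A group is \emph{of Heisenberg type $(q,r)$} if it is isomorphic to $\pi_1(P)/R$ for some such $P$ and some subgroup $R\subset\zz^r$.
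\end{definition}

\begin{alphtheorem}\label{thmA}
For every $n\ge1$ there is a constant $k(n)$ with the following property. Let $(X,\Delta)$ be an lc pair of dimension $n$ which is Calabi--Yau or, more generally, such that $-(K_X+\Delta)$ is nef or $\kappa(K_X+\Delta)=0$. Then $\porb(X,\Delta)$ has a normal subgroup $N$ of index at most $k(n)$ which is of Heisenberg type $(q,n-q)$ for some $0\le q\le n$.

Conversely, every group of Heisenberg type $(q,n-q)$ is the orbifold fundamental group of an lc Calabi--Yau pair of dimension $n$.
\end{alphtheorem}

Thus $N$ is a central extension of $\zz^{2q}$ by an abelian group with $n-q$ generators, and the class of the extension is algebraic. For $n=2$, the three values of $q$ give the abelian groups of rank at most two, the central quotients of the $H_k$, and $\zz^4$.

Theorem~\ref{thmA} implies \cite[Conjecture 2]{GLM}, which asks for a nilpotent subgroup of bounded index and rank at most $2n$. It is stronger than that conjecture and virtual nilpotency of length two taken together. For instance, the groups of unitriangular $4\times4$ matrices over $\mathbb F_p$ have both of these properties, but Theorem~\ref{thmA} excludes them once $p>k(n)$.

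We also classify the groups for three smaller classes of pairs.

\begin{alphtheorem}\label{thmB}
The subgroup $N$ in Theorem~\ref{thmA} can be chosen as follows.
\begin{enumerate}
\item If $(X,\Delta)$ is an lc Fano pair, then $N\simeq\pi_1(P)/R$ with $\dim P=n$ and $R\neq0$.
\item If $(X,\Delta)$ is a dlt Fano pair, then $N\simeq\zz^n/R$ with $R\ne0$.
\item If $(X,\Delta)$ is a klt Calabi--Yau pair, then $N\simeq\zz^{2q}\times C$, with $C$ finite abelian of rank at most $n-q$.
\end{enumerate}
In each case, every group listed is the orbifold fundamental group of an $n$-dimensional pair of the given kind.
\end{alphtheorem}

According to \cite[Conjecture 1]{GLM}, the group of an lc Fano pair should have a normal abelian subgroup of bounded index and rank at most $n$. By Theorem~\ref{thmB}, this is true for dlt pairs and false for lc pairs in every dimension $n\ge2$; see Example~\ref{ex:counter}.

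\subsection{A uniform Jordan property of length two}
Theorem~\ref{thmA} is deduced from a statement on finite groups, whose simplest form is the following.

\begin{alphtheorem}\label{thmC}
For every $n\ge 1$ there is a constant $j(n)$ with the following property. Let $Y$ be a smooth projective variety of dimension $n$ and irregularity $q$, such that the base of its MRC fibration has Kodaira dimension zero. Then every finite subgroup of $\Bir(Y)$ has a subgroup of index at most $j(n)$ which is a central extension of an abelian group of rank at most $2q$ by an abelian group of rank at most $n-q$.
\end{alphtheorem}

This applies to any finite group acting faithfully on an lc Calabi--Yau pair. The Jordan property for rationally connected varieties is due to Prokhorov and Shramov \cite{PS16} and Birkar \cite{Bir21}. Guld \cite{Gul}, building on \cite{PS14}, proved nilpotency of length two for every variety $Y$, with an index that depends on $Y$. We need an index independent of $Y$, since we apply the result along an infinite tower of covers.

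\subsection{Sketch of the proof of Theorem \ref{thmA}}
By \cite{FS} the group is residually finite, so we study the Galois groups $G$ of its finite covers $Y$. Let $Y\dashrightarrow Z$ be the MRC fibration. Then $\kappa(Z)=0$.

\smallskip
\noindent\underline{\textit{Step 1: the base.}} In Sections~\ref{sec:mult} and~\ref{sec:kod0} we bound the order of a finite group acting on $Z$ and trivially on $\Alb(Z)$. The main case is that of an abelian group acting on the base $W$ of a minimal fibration of $Z$. We estimate from both sides the multiplicities of divisors at a general point of $(W\times W)/G$. The use of diagonal quotients and of such multiplicity estimates is adapted from the proof of the index theorem in \cite{OAIb}, which treats canonical cyclic covers. We replace its Frobenius and chain arguments by a Wronskian and by Lemma~\ref{lem:zero}(3). Ordinary jets play a related role in \cite{HJL}.

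\smallskip
\noindent\underline{\textit{Step 2: the fibers.}} In Section~\ref{sec:rc} we find a valuation of $\cc(Y)$ over $\cc(Z)$ with bounded $G$-orbit and bounded residue degree. Its inertia group is central in its stabilizer. Its graded pieces give line bundles on an abelian variety, whose theta groups control the commutators of $G$, as in Zarhin's examples \cite{Zar14}.

\smallskip
\noindent\underline{\textit{Step 3: the limit.}} In Section~\ref{sec:proofs} we pass to the limit, starting from the pigeonhole argument of \cite[Section 4]{GLM}, and recover the bundle $P$ from the commutator pairing.

\smallskip
The proof relies on four results from recent preprints, stated in Theorem~\ref{thm:recent}. Our constants are not effective; in particular, we do not recover the value $7200$ for surfaces.

\section{Preliminaries}

We work over $\cc$ and use the language of \cite{KM98}. A pair $(X,\Delta)$ consists of a normal projective variety and an effective $\qq$-divisor with $K_X+\Delta$ $\qq$-Cartier. It is Calabi--Yau if $K_X+\Delta\equiv0$, and Fano if $-(K_X+\Delta)$ is ample. The invariants $\kappa$, $q$, $p_g$ and $\Alb$ of a variety are those of a smooth projective model. Birational automorphisms act on $\Alb$ by affine maps.

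A \emph{fibration} is a dominant rational map with irreducible general fiber. It is a \emph{$0$-fibration} if its very general fiber, possibly a point, has Kodaira dimension zero. The \emph{rank} of a group is its minimal number of generators. \emph{Bounded} means bounded in terms of the dimension $n$ alone.

\subsection{The orbifold fundamental group}
Let $(X,\Delta)$ be an lc pair and $U=X_{\rm reg}\setminus\operatorname{Supp}\Delta$. For a component $D$ of $\Delta$ with coefficient $a<1$, put $m_D=\lfloor 1/(1-a)\rfloor$. The group $\porb(X,\Delta)$ is obtained from $\pi_1(U)$ by killing the $m_D$-th power of a loop around each such $D$. It is finitely generated.

A normal subgroup of finite index defines a finite Galois cover $p\colon Y\to X$, \'etale over $U$, whose ramification index over $D$ divides $m_D$. Hence $K_Y+\Delta_Y=p^*(K_X+\Delta)$ defines an effective divisor $\Delta_Y$. The pair $(Y,\Delta_Y)$ is lc, and it is klt if $(X,\Delta)$ is.

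\subsection{Basic facts on groups}
Subquotients of a finitely generated virtually nilpotent group are finitely generated and residually finite. By Minkowski's theorem, finite subgroups of ${\rm GL}_{2n}(\zz)$ have bounded order. So a finite group acting on an abelian variety of dimension at most $n$ has a subgroup of bounded index acting by translations.

\begin{lemma}\label{lem:ext}
Let $1\to Q\to E\to T\to1$ be exact, with $Q$ finite and $T$ abelian of rank at most $s$. Then $E$ has an abelian subgroup of rank at most $s$ and index at most $|Q|!\,|Q|^{s+1}$. If $T\simeq\zz^s$, this subgroup meets $Q$ trivially.
\end{lemma}

\begin{proof}
The centralizer $E_1$ of $Q$ has index at most $|Q|!$. Choose $g_1,\dots,g_s\in E_1$ generating its image in $T$. Their commutators lie in $Q$ and are central in $E_1$. So the elements $g_i^{|Q|}$ commute, and they generate the required subgroup.
\end{proof}

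\subsection{Results from the literature}

\begin{theorem}\label{thm:recent}
\leavevmode
\begin{enumerate}
\item {\rm\cite[Theorem 1.3]{FS}} If $(X,\Delta)$ is lc and $-(K_X+\Delta)$ is nef, then $\porb(X,\Delta)$ is virtually nilpotent.
\item {\rm\cite[Theorem 11.1]{OAIa}, \cite{HJL}} An lc pair with $K_X+\Delta$ pseudoeffective has a good log minimal model.
\item {\rm\cite[Theorem 1.1]{OAIc}} For every $n$ there is an even integer $m>0$ with the following property. Let $S$ be smooth projective of dimension at most $n$, and let $B$ be a reduced snc divisor, possibly zero, with $\kappa(K_S+\frac12B)\ge0$. Then $|m(K_S+\frac12B)|$ is non-empty and defines a map whose image has dimension $\kappa(K_S+\frac12B)$.
\item {\rm\cite{LY}} On an abelian variety over $\cc(\pp^1)$ with trivial trace, the order of a rational torsion point is bounded in terms of the dimension.
\end{enumerate}
\end{theorem}

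Item (3) is stated in \cite{OAIc} for each dimension at least five. The form above follows by taking a product with an abelian variety. We also use the following older results.

\begin{theorem}\label{thm:old}
\leavevmode
\begin{enumerate}
\item {\rm\cite{Zha05}} If $(Y,\Delta)$ is lc and $-(K_Y+\Delta)$ is nef, then the base of the MRC fibration of a resolution of $Y$ has Kodaira dimension zero.
\item {\rm\cite{Kaw81,Kaw85}} Let $\kappa(Z)=0$. The Albanese map of $Z$ is a fibration. Any fibration $Z\dashrightarrow W$ with $W$ not uniruled is a $0$-fibration of variation zero, and $\kappa(W)=0$.
\item {\rm\cite{Amb05}} If $Y$ is klt, $K_Y\sim0$ and $Y\to W$ is a contraction, then there is a klt pair $(W,B)$ with $K_W+B\sim_\qq0$.
\item {\rm\cite{Amb05,Xu20}} If $(Y,\Delta)$ is a klt Calabi--Yau pair, then $\Aut^0(Y,\Delta)$ is an abelian variety, and its action on $\Alb(Y)$ defines an isogeny onto $\Alb(Y)$.
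\item {\rm\cite{CP19}} Let $(Q,B)$ be a log smooth klt pair with $K_Q+B$ pseudoeffective. For any line bundle $M\subset\Omega_Q^{\otimes a}$, the class $a(K_Q+B)-M$ is pseudoeffective.
\item {\rm\cite[Theorem 1.1]{FH23}} Let $T$ be an lc center of a pair $(Y,D)$ which is lc at the generic point of $T$. On a sufficiently high resolution $\mu\colon T'\to T^\nu$ of the normalization, we have $(K_Y+D)|_{T'}\equiv K_{T'}+\Theta+M'$ with $\mu_*\Theta\ge0$ and $M'$ nef.
\end{enumerate}
\end{theorem}

In (2), Kawamata's inequality $\kappa(Z)\ge\kappa(F)+\max\{\kappa(W),{\rm Var}\}$ applies because the fiber $F$ has a good minimal model and $\kappa(W)\ge0$, by Theorem~\ref{thm:recent}(2) and \cite{BDPP}. For (5), let $\alpha$ be a movable curve class. By \cite{CP19}, the orbifold cotangent bundle has non-negative minimal $\alpha$-slope, so $\mu^{\max}_\alpha(\Omega_Q)\le(K_Q+B)\cdot\alpha$. Maximal slopes are additive in tensor products \cite{GKP}, and (5) follows by duality \cite{BDPP}.

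\subsection{Fibrations of varieties with trivial canonical class}

\begin{lemma}\label{lem:zero}
Let $Z$ be a terminal projective variety with $K_Z\sim0$, and let $\psi\colon Z\dashrightarrow W$ be a $0$-fibration.
\begin{enumerate}
\item There is an effective Weil divisor $H$ on $Z$ such that $\cc(W)$ is generated by the ratios of sections of the multiples of $H$.
\item Let $G\subset\Bir(Z)$ be a finite group preserving $\cc(W)$. Then $\psi$ is birational to a contraction $Y\to W$, where $Y$ is canonical, $K_Y\sim0$, and $G$ acts regularly on $W$.
\item If $q(Z)=0$, every $0$-fibration of $Z\times Z$ is a product of two $0$-fibrations of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a resolution $\pi\colon Z'\to Z$ with a morphism $\psi'\colon Z'\to W$. Let $H=\pi_*\psi'^*H_W$ with $H_W$ effective and ample. We have $K_{Z'}\sim E\ge0$, where $E$ contains every exceptional divisor. A rational function in $H^0(Z,kH)$ restricts to a very general fiber $F$ with poles only along $E|_F\sim K_F$. It is therefore constant on $F$, and lies in $\cc(W)$. These functions generate $\cc(W)$ since $H_W$ is ample.

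(2) We may assume that $Z$ is $\qq$-factorial. The group $G$ acts on $Z$ by isomorphisms in codimension one. Making the choices in (1) equivariantly, we get an invariant $H$, so $G$ acts on the section ring $R(Z,H)$. Let $Y$ be a good minimal model of the klt pair $(Z,\varepsilon H)$, with its contraction onto $\operatorname{Proj}R(Z,H)$. The birational contraction $Z\dashrightarrow Y$ is crepant for $K_Z\sim0$, so $Y$ is canonical and $K_Y\sim0$.

(3) Apply (1) to $Z\times Z$. As $q(Z)=0$, we have $H\sim p_1^*H_1+p_2^*H_2$. By the K\"unneth formula, the fibration is the product of the Iitaka fibrations of $H_1$ and $H_2$. Both are $0$-fibrations, since the Kodaira dimension is additive on products.
\end{proof}

\section{Multiplicities at a general point}\label{sec:mult}

For an ample line bundle $L$ on a normal projective variety $V$ of positive dimension, and a very general point $x\in V$, put
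\[
\gamma(L)=\sup\{\ord_x(s)/k \mid k\ge1,\ 0\ne s\in H^0(V,kL)\}.
\]
This is a positive real number, independent of $x$. We prove an upper bound and a lower bound for it on finite quotients.

\subsection{The upper bound}
The first lemma uses the differentiation method of Ein, K\"uchle and Lazarsfeld \cite{EKL}; compare \cite{HK03,AI20}.

\begin{lemma}\label{lem:fib}
Let $d=\dim V$ and $\eta=2^{-d-2}$. There are a fibration $\phi\colon V\dashrightarrow U$ with $e=\dim U>0$, and positive integers $k,t$ with $t\ge\eta k\gamma(L)$, such that the closure $F$ of a general fiber has the following properties.
\begin{enumerate}
\item It is a component of the base locus of a non-empty linear system $\mathfrak d\subset|kL|$ whose members have multiplicity at least $t$ along $F$.
\item $L^{d-e}\cdot F\le (k/t)^eL^d$.
\item There is $0\le D\sim_\qq\lambda L$ with $\lambda\le dk/t$, such that $(V,D)$ is lc at the generic point of $F$ and has $F$ as an lc center.
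\end{enumerate}
\end{lemma}

\begin{proof}
Let $H_s(x)\subset H^0(V,kL)$ be the space of sections of order at least $s$ at a smooth point $x$, and let $\Bs_s(x)$ be its base locus. Put $t_0=\lfloor2\eta k\gamma(L)\rfloor$, so that $2^dt_0\le k\gamma(L)/2$. For $k$ large and divisible, $t_0\ge\eta k\gamma(L)$ and $H_{2^dt_0}(x)\ne0$. The $d+1$ numbers $\dim_x\Bs_{2^jt_0}(x)$, $0\le j\le d$, are constant for $x$ in a dense open set $V^\circ$. They are non-decreasing in $j$ and lie in $[0,d-1]$. So for some $t=2^jt_0$, the sets $\Bs_t(x)\subset\Bs_{2t}(x)$ have the same dimension $\delta<d$ at $x$. Let $F$ be a $\delta$-dimensional component of $\Bs_t(x)$ through $x$. It is also a component of $\Bs_{2t}(x)$.

We claim that, after shrinking $V^\circ$, the sections in $H_{2t}(x)$ have multiplicity at least $t$ along $F$. We may assume that $V^\circ$ has \'etale coordinates and that the spaces $H_t(x)$ and $H_{2t}(x)$ form trivial bundles on it. Let $\mathcal B\subset V^\circ\times V$ be the closed set with fibers $\Bs_t(x)$. We may also assume that every component of $\mathcal B$ meeting the diagonal contains it. Then $\{x\}\times F$ lies in a component $\mathcal B_0$ which dominates the second factor. Extend a given section to a family $s(x,y)$ vanishing to order $2t$ along the diagonal. Its derivatives in $x$ of order at most $t$ vanish to order $t$ along the diagonal, so they vanish on $\mathcal B$. At a general point of $\mathcal B_0$, the $x$-directions span the normal space. Hence $s$ has multiplicity at least $t$ along $\mathcal B_0$, which proves the claim.

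For general $y\in F$ we get $H_{2t}(x)\subset H_t(y)$, so $\Bs_t(y)\subset\Bs_{2t}(x)$. The larger set equals $F$ near $y$, and the smaller one has dimension $\delta$ at $y$. So $F$ is the only component of $\Bs_t(y)$ through $y$. The constructible set of points $y$ for which there is only one such component $F_y$ is therefore dense. The rule $y\mapsto F_y$ defines a rational map $\phi$ to a Chow variety, whose general fibers have closures $F_y$. This proves (1), with $\mathfrak d=|H_{2t}(x)|$ and $e=d-\delta$.

For (2), intersect $e$ general members of $\mathfrak d$ in turn, discarding at each step the components which do not contain $F$. The intersections are proper, and $F$ appears at the end with multiplicity at least $t^e$. For (3), the base ideal of $\mathfrak d$ is primary at the generic point of $F$, with log canonical threshold $c\le e/t$ there. Let $D$ be $c$ times the average of many general members of $\mathfrak d$.
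\end{proof}

\begin{proposition}\label{prop:upper}
Let $Y$ be a canonical projective variety of dimension $n$ with $K_Y\sim0$, and let $f\colon Y\to W$ be a contraction with $d=\dim W>0$. Let $G\subset\Bir(Y)$ be a finite group which fixes the volume form and descends to automorphisms of $W$. Let $L$ be an ample line bundle on $V=W/G$, and let $\phi\colon V\dashrightarrow U$ be as in Lemma~\ref{lem:fib}. Then one of the following holds:
\begin{enumerate}
\item $\gamma(L)\le c(n)\,(L^d)^{1/d}$, where $c(n)$ depends only on $n$;
\item there is a $G$-equivariant $0$-fibration $Y\dashrightarrow W'$ with $\cc(U)\subset\cc(W')\subsetneq\cc(W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F$ be the closure of a very general fiber of $\phi$, and let $\delta=d-e$ be its dimension. If $\delta=0$, Lemma~\ref{lem:fib}(2) gives (1), so assume $\delta>0$. Let $T\subset Y$ be the closure of a component of the corresponding fiber of $Y\dashrightarrow U$. By easy addition, $\kappa(T)\ge0$. Let $Y\dashrightarrow W'$ be the relative Iitaka fibration over the Stein factorization of $Y\dashrightarrow U$. It is a $G$-equivariant $0$-fibration. It contracts the general fibers of $f$, since they have Kodaira dimension zero. Thus $\cc(W')\subset\cc(W)$, and (2) holds unless $\kappa(T)=\delta$. We assume $\kappa(T)=\delta$ and prove (1).

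Let $G_T$ be the stabilizer of $T$. Choose a smooth projective model $S$ of $T/G_T$ such that the normalization $p\colon\tilde S\to S$ of $S$ in $\cc(T)$ maps to $T^\nu$ and has snc branch divisor $B$. The variety $S$ is birational to a very general fiber of $Y/G\dashrightarrow U$. So $S\to F$ has irreducible general fibers, and $\kappa(S)\ge0$ because $p_g(Y/G)=1$. We have $K_{\tilde S}=p^*(K_S+B')$ with $\frac12B\le B'\le B$. Since $2(K_S+\frac12B)=K_S+(K_S+B)$,
\[
\kappa(K_S+\tfrac12B)\ge\kappa(K_S+B)\ge\kappa(K_{\tilde S})\ge\delta.
\]
Take $m$ from Theorem~\ref{thm:recent}(3), and let $M$ be the free part of $|m(K_S+\frac12B)|$ on a resolution $S'\to S$. It defines a map whose image has dimension at least $\delta$.

Let $\mu\colon T'\to T^\nu$ be a high resolution mapping to $S'$; we omit pullbacks from the notation. The sections of $m(K_S+\frac12B)$ give sections of $mK_{\tilde S}$, hence of $mK_{T^\nu}$. Therefore $mK_{T'}\sim M+E$ with $\mu_*E\ge0$. The morphism $Y\to V$ is smooth at the generic point of $T$, so $T$ is an lc center of $(Y,D)$, where $D$ comes from Lemma~\ref{lem:fib}(3). Theorem~\ref{thm:old}(6) gives
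\[
E+m\Theta\equiv m\lambda L-M-mM'.
\]
This divisor is $\mu$-anti-nef and has effective pushforward. By the negativity lemma it is effective. Hence $m\lambda L-M$ is pseudoeffective on $T'$, and so on $S'$.

It follows that $M$ is numerically trivial on a very general fiber $\Phi$ of $S'\to F$. So $M^\delta$ is represented by an effective cycle containing such a fiber. Let $H$ be ample on $S'$ and $l=\dim\Phi$. As $M$ and $L$ are nef,
\[
H^l\cdot\Phi\le M^\delta\cdot H^l\le(m\lambda L)^\delta\cdot H^l=(m\lambda)^\delta(L^\delta\cdot F)(H^l\cdot\Phi).
\]
By Lemma~\ref{lem:fib}, we obtain $1\le(md)^\delta(k/t)^dL^d\le\big(md/(\eta\gamma(L))\big)^dL^d$, which is (1).
\end{proof}

\subsection{The lower bound}
The next estimate does not depend on the order of the group.

\begin{proposition}\label{prop:lower}
Let $(W,B)$ be a klt pair of dimension $d>0$ with $K_W+B\sim_\qq0$, and let $G\subset\Aut(W)$ be a finite abelian group. Put $V_1=W/G$ and $V_2=(W\times W)/G$, for the diagonal action. Let $L_1$ be an ample line bundle on $V_1$, let $L$ be its pullback to $W$, and let $L_2$ be the pullback of $L_1\boxtimes L_1$ to $V_2$. Then
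\[
\gamma(L_2)\ge\frac{(L^d)^{1/d}}{2^{2d+3}d(2d+1)}.
\]
\end{proposition}

\begin{proof}
Write $\gamma_i=\gamma(L_i)$ and $\widehat L=L\boxtimes L$. Products of sections show that $2\gamma_1\le\gamma_2$. Choose a log resolution $W'\to W$ and a log smooth klt pair $(W',B')$ with $K_{W'}+B'\sim_\qq E$, where $E$ is effective and exceptional.

\smallskip
\noindent\underline{\textit{Step 1: an invariant section vanishing on the diagonal.}}
By Theorem~\ref{thm:old}(5), every subsheaf of $\Omega_{W'}$ has non-positive degree against $L^{d-1}$. Take $\ell$ large and divisible, and a flag $W\supset W_1\supset\dots\supset W_{d-1}=C$ cut out by general members of $|\ell L|$. By the Mehta--Ramanathan theorem, $T_W|_C$ is nef. Put $\mathcal E=\Sym^j\Omega_{W_{\rm reg}}$. For a line bundle $M$ on $C$, the number $h^0(C,\mathcal E\otimes M)$ is zero if $\deg M<0$, and hence is at most $(\deg M+1)\rk\mathcal E$ otherwise. A non-zero section of $\mathcal E\otimes kL$ has vanishing orders $a_1,\dots,a_{d-1}\ge0$ along the flag, and a non-zero leading term in $H^0(C,\mathcal E\otimes(k-\ell\sum a_i)L)$. Thus, for all $j,k\ge0$,
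\[
h^0(W_{\rm reg},\mathcal E\otimes kL)\le(k/\ell+1)^{d-1}(k\ell^{d-1}L^d+1)\rk\mathcal E.
\]
Let $\tau=(L^d)^{1/d}/(4d)$. Vanishing to order $\tau k$ along the diagonal of $W_{\rm reg}\times W_{\rm reg}$ imposes at most
\[
\sum_{j<\tau k}h^0(W_{\rm reg},\Sym^j\Omega\otimes2kL)\le\frac{(\tau k)^d}{d!}(2k)^dL^d+o(k^{2d})
\]
conditions on the sections of $k\widehat L$. For large $k$ this is less than $h^0(k\widehat L)\sim k^{2d}(L^d/d!)^2$. So a non-zero section satisfies these conditions. The product of its $G$-translates is an invariant section $\sigma$ of some $k_0\widehat L$, of order at least $\tau k_0$ along the diagonal.

\smallskip
\noindent\underline{\textit{Step 2: the Wronskian.}}
Fix a very general $x\in W$, and put $z=(x,x)$ and $\Sigma=Gx\times Gx$. We also view $\Sigma$ as a subset of $Q=W'\times W'$. Let $k$ be a large multiple of $2k_0$, and put
\[
H=H^0(k\widehat L)^G=H^0(V_2,kL_2),\qquad N=\dim H,\qquad \nu=\lfloor k\gamma_2\rfloor.
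\]
The subspace $\sigma^{k/2k_0}\cdot H^0(\frac k2\widehat L)^G$ of $H$ has dimension $(2^{-2d}+o(1))N$. So $H$ has a basis $s_1,\dots,s_N$ with
\begin{equation}\label{eq:orders}
\sum_i\ord_z s_i\ge(2^{-2d-1}\tau+o(1))Nk.
\end{equation}
By the definition of $\gamma_2$, the space $H$ injects into the $\nu$-jets at a very general point of $Q$. Hence
\[
w=j^\nu s_1\wedge\dots\wedge j^\nu s_N\in H^0\big(Q,\textstyle\bigwedge^NJ^\nu(k\widehat L)\big)
\]
is non-zero. Up to a scalar it does not depend on the basis. Since $G$ is abelian, $G\times G$ preserves $H$. So $w$ has the same order $\mu$ at all points of $\Sigma$. Locally, its entries are the maximal minors of the matrix $(\partial^\alpha s_i)_{|\alpha|\le\nu}$, which gives
\begin{equation}\label{eq:mu1}
\mu\ge\sum_i\ord_zs_i-N\nu.
\end{equation}

\smallskip
\noindent\underline{\textit{Step 3: an upper bound for $\mu$.}}
The bundle $\bigwedge^NJ^\nu(k\widehat L)$ has a filtration by subbundles with graded pieces
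\[
\textstyle\bigotimes_{j\le\nu}\bigwedge^{r_j}(\Sym^j\Omega_Q)\otimes Nk\widehat L,\qquad \sum r_j=N.
\]
Project $w$ from the smallest step of the filtration which contains it. We get a non-zero section of $\Omega_Q^{\otimes a}\otimes Nk\widehat L$, with $a=\sum jr_j\le N\nu$, of order at least $\mu$ at every point of $\Sigma$.

Let $Q'\to Q$ be the blow-up of $\Sigma$, with exceptional divisor $E_\Sigma$. Our section embeds the line bundle $\mu E_\Sigma-Nk\widehat L$ in $\Omega_{Q'}^{\otimes a}$. Give $Q'$ the boundary pulled back from the two copies of $B'$. By Theorem~\ref{thm:old}(5), the class
\[
Nk\widehat L+a(p_1^*E+p_2^*E)-\big(\mu-(2d-1)a\big)E_\Sigma
\]
is pseudoeffective. Add $\varepsilon\widehat L$, for a rational $\varepsilon>0$, and push forward to $W\times W$. We obtain an effective divisor $\qq$-linearly equivalent to $(Nk+\varepsilon)\widehat L$, with multiplicity at least $\mu-(2d-1)a$ at every point of $\Sigma$. Taking its norm, we get an effective divisor $\qq$-linearly equivalent to $(Nk+\varepsilon)(L_1\boxtimes L_1)$ on $V_1\times V_1$, with at least the same multiplicity at the image $(\bar x,\bar x)$ of $z$.

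For every $b$, the space $H^0(V_1,bL_1)$ has a basis with linearly independent initial forms at $\bar x$, all of degree at most $b\gamma_1$. By the K\"unneth formula, non-zero sections of $b(L_1\boxtimes L_1)$ have order at most $2b\gamma_1$ at $(\bar x,\bar x)$. Letting $\varepsilon\to0$, we conclude that
\begin{equation}\label{eq:mu2}
\mu\le(2d-1)N\nu+2Nk\gamma_1.
\end{equation}
Combining \eqref{eq:orders}, \eqref{eq:mu1} and \eqref{eq:mu2} and letting $k\to\infty$, we find
\[
2^{-2d-1}\tau\le2d\gamma_2+2\gamma_1\le(2d+1)\gamma_2.\qedhere
\]
\end{proof}

\section{Finite groups acting in Kodaira dimension zero}\label{sec:kod0}

This section is devoted to the following bound. For bounds depending on the variety, see \cite{PS14}.

\begin{proposition}\label{prop:kod0}
Let $Z$ be a projective variety of dimension $n$ with $\kappa(Z)=0$. A finite group $G\subset\Bir(Z)$ acting trivially on $\Alb(Z)$ has bounded order.
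\end{proposition}

We argue by induction on $n$, the case $n=0$ being trivial. We first treat groups acting along the fibers of a fibration.

\begin{lemma}\label{lem:kernel}
Assume Proposition~\ref{prop:kod0} in dimension less than $n$. Let $Z$ be as above, and let $f\colon Z\dashrightarrow W$ be a $0$-fibration with $\dim W>0$ and $q(W)=q(Z)$. Assume that $W$ is rationally connected or not uniruled. Then a finite group $G_0\subset\Bir(Z)$ acting trivially on $W$ has bounded order.
\end{lemma}

\begin{proof}
We may assume that $Z$ and $W$ are smooth, that $f$ is a morphism, and that $G_0$ acts regularly. Let $W^\circ$ be a dense open set over which $f$ is smooth. Let $J\to W^\circ$ be the abelian scheme of translations of the Albanese varieties of the fibers $F$. It has relative dimension $q(F)\le n$. A subgroup of $G_0$ of bounded index acts trivially on $H^1(F,\zz)$, hence on $\Alb(F)$ by translations. This defines a homomorphism from that subgroup to the torsion sections of $J$. Its kernel has bounded order by induction. It remains to bound the order of a torsion section.

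As $q(W)=q(Z)$, the restriction $H^1(Z,\qq)\to H^1(F,\qq)$ is zero. By the global invariant cycle theorem, the monodromy has no non-zero invariants in $H^1(F,\qq)\simeq H_1(F,\qq)$.

If $W$ is not uniruled, then $f$ has variation zero by Theorem~\ref{thm:old}(2). So the monodromy group is finite, of bounded order $b$. The sum of its elements acts as zero on $H_1(F,\qq)$, hence $b$ kills every torsion section.

If $W$ is rationally connected, by \cite{Kol00,Kol03} there are an open set $C\subset\pp^1$ and a morphism $C\to W^\circ$ which is surjective on fundamental groups. The pullback of $J$ to $C$ has no monodromy invariants, so it has trivial trace. Pullback preserves the order of torsion sections, and Theorem~\ref{thm:recent}(4) applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kod0}]
\underline{\textit{Step 1: we may assume $p_g(Z)=1$.}}
The least $m>0$ for which $Z$ has a non-zero $m$-canonical form is bounded, by Theorem~\ref{thm:recent}(3). Let $\tilde Z$ be the $\mu_m$-cover obtained by taking an $m$-th root of this form. Then $\kappa(\tilde Z)=0$ and $p_g(\tilde Z)=1$. The lifts of the elements of $G$ form a finite group $\tilde G\subset\Bir(\tilde Z)$ in which $\mu_m$ is central.

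Suppose that an element of $\tilde G$ acts on $\Alb(\tilde Z)$ as the translation by $t$. Then $t$ is fixed by the linear action of $\mu_m$, and maps to zero in $\Alb(Z)$. The endomorphism $\sum_{\zeta\in\mu_m}\zeta_*$ factors through $\Alb(Z)$, so $mt=0$. Hence $\tilde G$ acts on $\Alb(\tilde Z)$ through a group of bounded order. It suffices to bound the kernel, so we replace $Z$ by $\tilde Z$.

\smallskip
\noindent\underline{\textit{Step 2: we may assume that $G$ is abelian and fixes the volume form $\omega$.}}
Take a smooth model on which $G$ acts regularly. Let $g\in G$ act on an elliptic curve $E$ by a translation of the same order. Then $(Z\times E)/\langle g\rangle$ is smooth of Kodaira dimension zero. By Theorem~\ref{thm:recent}(3), $g$ fixes $\omega^{\otimes m}$ for an integer $m$ depending only on $n$. So the stabilizer of $\omega$ has bounded index.

Next, a finite group whose abelian subgroups have order at most $a$ has order at most $(a!)^a$. Indeed, each Sylow subgroup has a self-centralizing normal abelian subgroup. So it is enough to treat abelian groups.

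\smallskip
\noindent\underline{\textit{Step 3: non-uniruled bases.}}
Suppose that there is an equivariant fibration $Z\dashrightarrow W$ with $W$ not uniruled, $0<\dim W<n$ and $q(W)=q(Z)$. By Theorem~\ref{thm:old}(2) and induction, the image of $G$ in $\Bir(W)$ has bounded order. So has the kernel, by Lemma~\ref{lem:kernel}, and we are done. This applies to the Albanese map if $0<q(Z)<n$. If $q(Z)=n$, then $G$ is trivial.

We may thus assume that $q(Z)=0$. Composing with MRC fibrations, we may also assume that the base of every equivariant fibration with positive-dimensional fibers is rationally connected.

\smallskip
\noindent\underline{\textit{Step 4: a minimal fibration.}}
Choose an equivariant $0$-fibration $Z\dashrightarrow W$ with $d=\dim W>0$ minimal; the identity is allowed. By Lemma~\ref{lem:kernel}, it suffices to bound the order $g$ of the image $\bar G$ of $G$ in $\Bir(W)$. A terminal minimal model of $Z$ has trivial canonical class, so Lemma~\ref{lem:zero}(2) provides a model $Y\to W$. By Theorem~\ref{thm:old}(3), Proposition~\ref{prop:lower} applies to $W$ and $\bar G$. We use its notation and put $v=L_1^d$, so that
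\[
L^d=gv,\qquad L_2^{2d}=\tbinom{2d}{d}gv^2.
\]
Below, the $c_i$ are positive constants depending only on $n$.

Apply Proposition~\ref{prop:upper} to $Y\to W$ and $L_1$. The second alternative contradicts the minimality of $d$. So $\gamma(L_1)\le c_1v^{1/d}$.

Now apply it to $Y\times Y\to W\times W$, the diagonal action, and $L_2$. The first alternative gives $\gamma(L_2)\le c_2\,g^{1/2d}v^{1/d}$. In the second, Lemma~\ref{lem:zero}(3) shows that $W'=W_1\times W_2$, where each $Z\dashrightarrow W_i$ is an equivariant $0$-fibration with $\cc(W_i)\subset\cc(W)$. By minimality, each $W_i$ is a point or is birational to $W$. Since $0<\dim W'<2d$, we may assume that $W_1=W$ and that $W_2$ is a point. Then $\phi\colon V_2\dashrightarrow U$ factors through the first projection $V_2\to V_1$.

In this case, Lemma~\ref{lem:fib}(1) gives a non-zero section of $k(L\boxtimes L)$ of order at least $t$ along $\bar Gx\times W$, with $x$ very general. Restrict it to $W\times\{y\}$ for a general $y$, and take the norm to $V_1$. This yields
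\[
\gamma(L_1)\ge t/k\ge2^{-2d-2}\gamma(L_2).
\]
So in both alternatives $\gamma(L_2)\le c_3\,g^{1/2d}v^{1/d}$. On the other hand, Proposition~\ref{prop:lower} gives $\gamma(L_2)\ge c_4\,g^{1/d}v^{1/d}$. Therefore $g\le(c_3/c_4)^{2d}$.
\end{proof}

\section{Finite groups acting on rationally connected fibrations}\label{sec:rc}

We now prove a refinement of Theorem~\ref{thmC}. For an abelian variety $A=\cc^q/\Lambda$, we view the elements of $\NS(A)$ as real alternating forms on $\cc^q$.

\begin{proposition}\label{prop:finite}
Let $Y$ be a smooth projective variety of dimension $n$, with MRC fibration $Y\dashrightarrow Z$, and assume that $\kappa(Z)=0$. Put $A=\Alb(Y)$, $q=\dim A$ and $r=n-\dim Z\le n-q$. Every finite group $G\subset\Bir(Y)$ has a subgroup $H$ of bounded index, with a central subgroup $I\subset H$, such that:
\begin{enumerate}
\item $I$ has rank at most $r$, and $H/I$ is abelian of rank at most $2q$;
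\item $H$ acts on $A$ by translations, and $I$ is a subgroup of bounded index in the kernel of this action;
\item if $g_l,h_l\in H$ act on $A$ as the translations by $x_l,y_l\in\cc^q$, and if $\sum_lE(x_l,y_l)=0$ for all $E\in\NS(A)$, then $\prod_l[g_l,h_l]^e=1$. Here the integer $e>0$ depends only on $n$.
\end{enumerate}
\end{proposition}

The key is the following lemma. It is a version over a function field of the almost fixed point property of \cite{PS16}. The treatment of the semilinear action in its first step follows the ideas of \cite{Gul}.

\begin{lemma}\label{lem:val}
Let $Y\dashrightarrow Z$ be a fibration whose general fiber is rationally connected of dimension $r\le n$. Let $G\subset\Bir(Y)$ be a finite group preserving $K=\cc(Z)$. Then $\cc(Y)$ has a valuation, trivial on $K$, such that the value group is free abelian of rank $r$, the residue field has bounded degree over $K$, and the valuation ring has bounded $G$-orbit.
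\end{lemma}

\begin{proof}
We will use that a valuation has at most $D$ extensions to a field extension of degree $D$, each with ramification index and residue degree at most $D$.

\smallskip
\noindent\underline{\textit{Step 1: Fano fibers.}}
Assume that the generic fiber $F$ is a terminal Fano variety over $K$, on which $G$ acts by semilinear automorphisms. By \cite{Bir21}, there is a bounded $m$ such that $M=-mK_F$ is very ample, and such that $M^r$ and the dimension of $E=H^0(F,M)$ are bounded. The group $G$ acts semilinearly on $E$. The kernel $G_0$ of its action on $K$ acts linearly and faithfully. By Jordan's theorem and \cite[Theorem 1.41]{Isa08}, $G_0$ has a characteristic abelian subgroup $G_1$ of bounded index.

Decompose $E=\bigoplus E_\chi$ into non-zero eigenspaces of $G_1$. They are permuted by $G$. The subgroup $H$ preserving each of them has bounded index and contains $G_1$. Put $H_0=H\cap G_0$, $b=[H_0:G_1]$ and $u=(\dim E)!$. Each space
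\[
E'_\chi=\Sym^{ub}E_\chi\otimes(\det E_\chi)^{-ub/\dim E_\chi}
\]
is a semilinear representation of $H/G_1$. After choosing a generator $\delta$ of $\det E_\chi$, its elements define sections of $ubM$.

Let $p\in F$ be a closed point. There are $\chi$ and $s\in E_\chi$ such that $s$ vanishes nowhere on the $H_0$-orbit of $p$. The product of the $H_0/G_1$-translates of $s^u\otimes\delta^{-u/\dim E_\chi}$ lies in $(E'_\chi)^{H_0}$ and does not vanish at $p$. The group $H/H_0$ acts faithfully on $K$. So by Hilbert's Theorem 90, $(E'_\chi)^{H_0}$ is spanned over $K$ by $H$-invariant vectors. It follows that the sections of $ubM$ which span $H$-stable $K$-lines have no common zero.

These sections define a finite morphism. So we can choose $s_0,\dots,s_r$ among them such that the ratios $t_i=s_i/s_0$ are algebraically independent over $K$. The degree of $K(F)$ over $K(t_1,\dots,t_r)$ is at most $(ubM)^r$, which is bounded. Every element of $H$ multiplies each $t_i$ by an element of $K^*$. Hence $H$ preserves the lexicographic monomial valuation of $K(t_1,\dots,t_r)$ over $K$. Any extension of it to $K(F)$ has the required properties.

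\smallskip
\noindent\underline{\textit{Step 2: the general case.}}
We use induction on $r$, taking the trivial valuation if $r=0$. If $r>0$, a $G$-equivariant MMP over $Z$, started from a smooth model, ends with a $G$-Mori fiber space $Y'\to Y_1$ \cite{BCHM,Pro21}. Step 1 gives a valuation $v$ of $\cc(Y)$ over $\cc(Y_1)$. The general fiber of $Y_1\to Z$ is rationally connected, so induction gives a valuation $w$ of $\cc(Y_1)$ over $K$. Extend $w$ to the residue field of $v$, which can be done in boundedly many ways. The composite of $v$ with this extension has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Note that $A=\Alb(Z)$, and that $q\le\dim Z$ by Theorem~\ref{thm:old}(2).

\smallskip
\noindent\underline{\textit{Step 1: the central subgroup.}}
Let $v$ be given by Lemma~\ref{lem:val}, with residue field $K'$ of degree $c$ over $K=\cc(Z)$. Let $H$ be the stabilizer of its valuation ring. Being finite, $H$ acts trivially on the ordered value group. Choose a basis $\lambda_1,\dots,\lambda_r$ of that group, and put
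\[
E_j=\{v\ge\lambda_j\}/\{v>\lambda_j\}.
\]
This is a $K'$-line with a semilinear action of $H$. Let $I$ be the kernel of the action of $H$ on $K'$. It has index at most $c$ in the kernel of the action on $K$, and it acts on $E_j$ by a character $\chi_j\colon I\to\cc^*$.

If $g\in I$ is killed by all the $\chi_j$, it acts trivially on the graded algebra of $v$. Then all its eigenvalues on $\cc(Y)$ are $1$, so $g=1$. Thus $I$ embeds in $(\cc^*)^r$ and has rank at most $r$. Since $H$ fixes $\cc$, we have $\chi_j(hgh^{-1})=\chi_j(g)$ for $h\in H$ and $g\in I$. So $I$ is central in $H$.

\smallskip
\noindent\underline{\textit{Step 2: the action on the base.}}
Replace $Z$ by a terminal minimal model, and put $A'=\Aut^0(Z)$. By Theorem~\ref{thm:old}(4), $A'\to A$ is an isogeny. Its degree $b$ is bounded by Proposition~\ref{prop:kod0}. Shrink $H$, keeping $I$, so that it acts on $A$ by translations. Its image $\bar H\subset\Bir(Z)$ consists of isomorphisms in codimension one, so it acts on global vector fields and normalizes $A'$. It centralizes $A'$, because conjugation is compatible with the isogeny.

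Let $T\subset A'$ be the preimage of the finite group of translations of $A$ induced by $H$. Then $T\bar H$ is finite, and $T\bar H=TG_0$, where $G_0$ is the kernel of its action on $A$. By Proposition~\ref{prop:kod0}, $G_0$ has bounded order. So after shrinking $H$ again, it acts on $Z$ through $A'$, and (2) holds. Now $H/I$ is an extension of a finite subgroup of $A$ by a group of bounded order. Shrinking $H$ once more by Lemma~\ref{lem:ext}, we obtain (1).

\smallskip
\noindent\underline{\textit{Step 3: commutators.}}
The $K$-line $\bigwedge_K^cE_j$ has a semilinear action of $H$, in which $I$ acts by $\chi_j^c$. It is the generic fiber of an $H$-linearized reflexive sheaf of rank one on $Z$: take the double dual of the sum of the translates of any non-zero coherent subsheaf. The $A'$-orbit of a smooth point lies in $Z_{\rm reg}$. Pulling back by the orbit map, we get an $H$-linearized line bundle $M_j$ on $A'$. Its Chern class $\varepsilon_j$ lies in $\NS(A')\subset\NS(A)\otimes\qq$.

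Let $g,h\in H$ act on $A$ as the translations by $x,y\in\cc^q$. Then $g^b$ and $h^b$ act on $A'$ as the translations by $bx$ and $by$. Their commutator is $[g,h]^{b^2}\in I$. The commutator formula for the theta group of $M_j$ \cite[Section 6.3]{BL04} gives
\[
\chi_j([g,h])^{cb^2}=\exp\big(\pm2\pi i\,b^2\varepsilon_j(x,y)\big),
\]
where the sign depends only on conventions. Under the hypothesis of (3), every $\chi_j$ therefore kills $\prod_l[g_l,h_l]^{cb^2}$, so this element is trivial. As $cb^2$ is bounded, (3) follows.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

Theorem~\ref{thmC} is contained in Proposition~\ref{prop:finite}(1). The existence statements in Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{sec:ex}. Here we prove the rest.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Put $\Gamma=\porb(X,\Delta)$. We claim that $\Gamma$ is virtually nilpotent, and that Proposition~\ref{prop:finite} applies to a resolution of each cover of $X$ defined by a finite quotient of $\Gamma$. If $-(K_X+\Delta)$ is nef, this follows from Theorems~\ref{thm:recent}(1) and~\ref{thm:old}(1). If $\kappa(K_X+\Delta)=0$, a good log minimal model $(X',\Delta')$ is an lc Calabi--Yau pair. Outside $\lfloor\Delta'\rfloor$ and a set of codimension two, $X'$ embeds in $X$ compatibly with the boundaries. So $\Gamma$ is a quotient of $\porb(X',\Delta')$, the covers of $X$ are birational to the corresponding covers of $X'$, and the claim follows again.

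\smallskip
\noindent\underline{\textit{Step 1: a tower of covers.}}
Choose normal subgroups of finite index $\Gamma_1\supset\Gamma_2\supset\cdots$ such that every subgroup of finite index contains one of them. They have trivial intersection. Let $Y_i$ be the corresponding covers, $G_i=\Gamma/\Gamma_i$ and $A_i=\Alb(Y_i)$. The dimensions of the $A_i$ are non-decreasing and at most $n$. So we may assume that they all equal $q$. The maps $A_i\to A_1$ are then isogenies.

Let $\tilde U\to U$ be the covering with group $\Gamma$. The surjection $\pi_1(\tilde U/\Gamma_i)\to\pi_1(A_i)$ kills the loops around divisors of $Y_i$, so it factors through $\Gamma_i$. Hence the Albanese map of $Y_1$ lifts to a map $\alpha\colon\tilde U\to\cc^q$. The action of $\Gamma$ on $A_1$ lifts uniquely to an affine action $\rho$ on $\cc^q$ for which $\alpha$ is equivariant. Then $A_i=\cc^q/\rho(\Gamma_i)$, and $\rho$ induces the action of $G_i$ on $A_i$.

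\smallskip
\noindent\underline{\textit{Step 2: the central extension.}}
Let $I_i\subset H_i\subset G_i$ be given by Proposition~\ref{prop:finite}. The preimage of $H_i$ has bounded index in $\Gamma$. The elements of $\ker\rho$ which map into $I_i$ form a subgroup of bounded index in $\ker\rho$. Both $\Gamma$ and $\ker\rho$ are finitely generated, so they have finitely many subgroups of a given index. After passing to a subsequence, these two subgroups do not depend on $i$. Call them $N$ and $C$.

We have $C\subset N$ and $[N,C]\subset\Gamma_i$ for all $i$. So $C$ is central in $N$. For each prime $p$ the group $N/C^p$ is residually finite, so $C\cap\Gamma_i\subset C^p$ for large $i$. Then $C/C^p$ is a subquotient of $I_i$. Hence $C$ has rank at most $n-q$.

The group $\rho(N)$ is a lattice of translations, and $N/C$ is an extension of it by a group of bounded order. By Lemma~\ref{lem:ext}, after shrinking $N$ by a bounded index we have a central extension
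\begin{equation}\label{eq:ext}
1\to C\to N\xrightarrow{\ \rho\ }\Lambda\to1.
\end{equation}
Here $A=\cc^q/\Lambda$ is an abelian variety isogenous to the $A_i$.

\smallskip
\noindent\underline{\textit{Step 3: the torus bundle.}}
Let $\omega\colon\bigwedge^2\Lambda\to C$ be the commutator pairing, and let $\mathcal T\subset\bigwedge^2\Lambda$ be the annihilator of $\NS(A)$. By Proposition~\ref{prop:finite}(3), $\omega(e\mathcal T)$ lies in every $\Gamma_i$, so it is trivial. Replacing $N$ by the preimage of $e\Lambda$, we may assume that $\omega$ is trivial on $\mathcal T$. This property, the sequence \eqref{eq:ext} and the bound on the rank of $C$ pass to any subgroup $N'\subset N$ of finite index, with $C\cap N'$ and $\rho(N')$ in place of $C$ and $\Lambda$. Taking the normal core, we may assume that $N$ is normal in $\Gamma$. Its index is still bounded.

Write $C=\zz^{n-q}/R$. As $\bigwedge^2\Lambda/\mathcal T$ is free, $\omega$ lifts to a homomorphism $\bigwedge^2\Lambda/\mathcal T\to\zz^{n-q}$. The subgroup $\NS(A)$ is saturated in $H^2(A,\zz)$, so the components of the lift lie in $\NS(A)$. Up to a fixed sign, the commutator pairing of the fundamental group of a principal torus bundle over $A$ is given by its Chern classes. So the lift is the commutator pairing of $\pi_1(P)$ for an algebraic principal $(\cc^*)^{n-q}$-bundle $P\to A$. A central extension of a free abelian group is determined by its commutator pairing. Therefore $N\simeq\pi_1(P)/R$.
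\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
We keep the notation of the previous proof. Let $(Y,\Delta_Y)$ be the cover defined by $N$.

\smallskip
\noindent\underline{\textit{Case 1: lc Fano pairs.}}
Suppose that $R=0$. Then $C\simeq\zz^r$ with $r=n-q$, and $N$ is torsion-free. Let $Y'\to Y$ be a log resolution of $(Y,\Delta_Y)$ which is an isomorphism over $\tilde U/N$. Let $D$ be the sum of the exceptional divisors and of the strict transform of $\lfloor\Delta_Y\rfloor$. Loops around the other divisors have finite order in $N$, hence are trivial. So we have a homomorphism $\pi_1(Y'\setminus D)\to N$.

Fix a large prime $p$, and an index $i$ with $\Gamma_i\subset N$ and $C\cap\Gamma_i\subset C^p$. The group $I_i$ has rank at least $r$, so the MRC base of a resolution of $Y_i$ has dimension $q$. Hence the general fiber $F_i$ of its Albanese map is rationally connected. The general fiber $F$ of the morphism $Y'\to A$ induced by $\alpha$ is birational to $F_i/C$, so it is rationally connected too.

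Since $H^1(F,\mathcal O_F)=0$, the homomorphism $\pi_1(F\setminus D)\to C\simeq\zz^r$ is given by the winding numbers of units $u_1,\dots,u_r$ on $F\setminus D$. The Galois cover $F_i/C^p\dashrightarrow F$ has group $(\zz/p\zz)^r$, and is obtained by adjoining the $p$-th roots of the $u_j$. So $(\zz/p\zz)^r$ acts faithfully on $\cc(u_1^{1/p},\dots,u_r^{1/p})$, which is the function field of a rationally connected variety. As $p$ is large, Proposition~\ref{prop:finite} shows that this variety has dimension at least $r$. Thus $d\log u_1\wedge\dots\wedge d\log u_r$ is a non-zero section of $K_F+D|_F$.

It follows that $K_{Y'}+D$ is pseudoeffective. Otherwise an MMP for it would end with a Mori fiber space \cite{BCHM}. All its steps would be over $A$, which contains no rational curve, and this contradicts $h^0(K_F+D|_F)>0$. Pushing forward to $Y$, we contradict the ampleness of $-(K_Y+\Delta_Y)$. So $R\ne0$.

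\smallskip
\noindent\underline{\textit{Case 2: dlt Fano pairs.}}
The covers $Y_i$ are rationally connected \cite[Section 4]{GLM}. So $q=0$, and Case 1 gives the result.

\smallskip
\noindent\underline{\textit{Case 3: klt Calabi--Yau pairs.}}
By Theorem~\ref{thm:old}(4), $\Aut^0(Y_i,\Delta_i)\to A_i$ is an isogeny. As in Step 2 of the proof of Proposition~\ref{prop:finite}, $H_i$ lies in a finite group $TG_0\subset\Aut(Y_i)$, where $T$ is central and $G_0$ acts trivially on $A_i$. By Proposition~\ref{prop:finite}(2), $G_0$ has an abelian subgroup of bounded index. Hence so has $G_i$. Passing to a subsequence as before, we see that $\Gamma$ has an abelian subgroup of bounded index.

So we may assume that $N$ is abelian, and then $N\simeq\zz^{2q}\times C$. Since $\lfloor\Delta\rfloor=0$, we have $b_1(N)=b_1(Y_{\rm reg})$. The exceptional divisors of a resolution of $Y$ have linearly independent classes, so $b_1(Y_{\rm reg})=2q(Y)\le2q$. Hence $C$ is finite.
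\end{proof}

\section{Examples and Questions}\label{sec:ex}

\subsection{Realizing the groups}
Fix a group $\pi_1(P)/R$ of Heisenberg type $(q,r)$ over an abelian variety $A$, with $q+r=n$. After changing coordinates on the torus, $R=\bigoplus_jm_j\zz$ with $m_j\ge0$. The bundle $P$ is the complement of the coordinate hyperplanes in a sum of line bundles $L_1\oplus\dots\oplus L_r$. The group does not change if $L_j$ is tensored with an $m_j$-th power. So we may take $L_j$ as ample as we like when $m_j>0$. The first example extends the ruled surfaces of \cite{CDY,GLM}.

\begin{example}[lc Calabi--Yau pairs]\label{ex:cy}
Let $\pi\colon X\to A$ be the fiber product of the $\pp^1$-bundles compactifying the $L_j$. Let $D_j^0$ and $D_j^\infty$ be the pullbacks of their zero sections and their sections at infinity. Then $K_X+\sum_j(D_j^0+D_j^\infty)\sim0$ and $D_j^0\sim D_j^\infty+\pi^*L_j$. For $m_j>0$ the system $|D_j^0|$ is free; let $Q_j\in|3D_j^0|$ be general. Put
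\[
\Delta=\sum_jD_j^\infty+\sum_{m_j=0}D_j^0+\sum_{m_j>0}\Big(\big(1-\tfrac1{m_j}\big)D_j^0+\tfrac1{3m_j}Q_j\Big).
\]
The pair $(X,\Delta)$ is log smooth, lc and Calabi--Yau. The $Q_j$ have coefficients less than $\frac12$, so they do not affect the group. A loop around $D_j^0$ is the $j$-th basis vector of $\zz^r$. Hence $\porb(X,\Delta)\simeq\pi_1(P)/R$.
\end{example}

\begin{example}[dlt Fano and klt Calabi--Yau pairs]\label{ex:ab}
Let $q=0$, and let $D_0,\dots,D_n$ be the coordinate hyperplanes of $\pp^n$. Put $a_j=1-\frac1{m_j}$ if $m_j>0$, and $a_j=1$ otherwise. The dlt pair $(\pp^n,D_0+\sum_{j\ge1} a_jD_j)$ has group $\zz^n/R$. It is Fano if $R\ne0$.

For $m\ge1$, give $0,\infty\in\pp^1$ the coefficient $1-\frac1m$, and six other points the coefficient $\frac1{3m}$. This is a klt Calabi--Yau pair with group $\zz/m\zz$. Products of $n-q$ such pairs with an abelian variety of dimension $q$ realize all the groups in Theorem~\ref{thmB}(3).
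\end{example}

\begin{example}[lc Fano pairs]\label{ex:fano}
Assume that $R\ne0$, say $m_r>0$. By Example~\ref{ex:ab}, we may assume $n\ge2$. Let $(X',\Delta')$ be the pair of Example~\ref{ex:cy} for the indices $j<r$. For $L_r$ sufficiently ample, $M=\pi^*L_r+\sum_{j<r}D_j^\infty$ is ample on $X'$. Let $X$ be the projective cone over $(X',M)$. The complement of the vertex is the total space of $M$, and the zero section $D_r^0$ is ample on $X$.

Let $\Delta''$ be the cone over $\Delta'$. The pair $(X,\Delta''+D_r^0)$ is lc and Calabi--Yau, as one sees on the $\pp^1$-bundle over $X'$ which resolves the vertex. So
\[
\big(X,\ \Delta''+(1-\tfrac1{m_r})D_r^0\big)
\]
is an lc Fano pair of dimension $n$. Removing the vertex and the cones over the $D_j^\infty$ leaves the total space of $L_1\oplus\dots\oplus L_r$. As in Example~\ref{ex:cy}, the orbifold fundamental group is $\pi_1(P)/R$.
\end{example}

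This completes the proofs of Theorems~\ref{thmA} and~\ref{thmB}.

\subsection{Failure of abelianity for log canonical Fano pairs}

\begin{example}\label{ex:counter}
Example~\ref{ex:fano} contradicts \cite[Conjecture 1]{GLM} in three ways. For $n\ge2$ and $q=1$, it realizes the quotient of $H_1$ by the subgroup of index $m$ of its center. An abelian subgroup of this quotient has index at least $m$, so the index is unbounded. For $n\ge3$ and $q=1$, it realizes $H_1$ itself, which is not virtually abelian. For $n\ge3$ and $q=n-1$, it realizes $\zz^{2n-2}$, whose rank exceeds $n$.
\end{example}

Theorem~\ref{thmA} leaves open the size of the index. Our proof uses several ineffective boundedness theorems and gives no estimate for it.

\begin{question}
Can $k(n)$ be bounded explicitly? What is its optimal value for $n=3$?
\end{question}

\end{document}
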